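\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathfrak S}
\newcommand{\FR}{\mathfrak F}
\newcommand{\Dr}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\op}{\mathrm{op}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp global well-posedness of the KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the KP-I equation on $\R^2$ is globally well-posed in $H^{s,0}$ for every $s\ge-1/2$, for data of any size, and that it is ill-posed for $s<-1/2$. The range contains $L^2$ and the scaling-critical exponent. Local well-posedness was previously known for $s>1/2$.
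\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the initial value problem for the KP-I equation
\begin{equation}\label{kp}
\begin{cases}
\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\partial_x(u^2)/2=0,\\
u(x,y,0)=\phi(x,y),
\end{cases}
\end{equation}
for a real function $u$ on $\R^2\times\R$. Reversing the sign of the nonlocal term gives KP-II. Both equations describe long waves that vary slowly in the direction $y$. We take data in the spaces $H^{s,0}=L^2_yH^s_x$. The symmetry
\begin{equation}\label{scaling}
u(x,y,t)\mapsto\lambda^2u(\lambda x,\lambda^2y,\lambda^3t)
\end{equation}
makes $s=-1/2$ the critical exponent. The conserved mass $\int u^2$ corresponds to $s=0$.

KP-II is globally well-posed in $L^2$ by Bourgain's theorem \cite{Bo}, and Hadac, Herr and Koch \cite{HHK} reached the critical exponent. For KP-I the flow map is not $C^2$ in any anisotropic Sobolev space \cite{MST1}, nor uniformly continuous in the energy space \cite{KT}. Global solutions were constructed at the level of a higher conservation law in \cite{MST2,Ke}, and in the energy space by Ionescu, Kenig and Tataru \cite{IKT}. Guo, Peng and Wang \cite{GPW} obtained local well-posedness in $H^{s,0}$ for $s\ge1$, and Guo and Molinet \cite{GM} obtained it, with unconditional uniqueness, for $s>3/4$. The best result known to us is local well-posedness for $s>1/2$, due to Guo \cite{Guo} and, independently, to Kinoshita, Sanwal and Schippa \cite{KSS}. Well-posedness in $L^2$ is singled out as an open problem in \cite{Guo}. In the other direction, Carles \cite{Ca} proved norm inflation for $s<-1$.

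We determine the exact range.

\begin{theorem}\label{main}
Let $s\ge-1/2$ and $T>0$.

(a) For every $\phi\in H^{\infty,0}$, \eqref{kp} has a unique solution $u(t)=S_t\phi$ in $C(\R;H^{\infty,0})$. If $\norm{\phi}_{H^{-1/2,0}}$ is small enough, then
\[
\sup_{t\in\R}\norm{S_t\phi}_{H^{-1/2,0}}\les\norm{\phi}_{H^{-1/2,0}}.
\]
If $s>-1/2$, then $\sup_{|t|\le T}\norm{S_t\phi}_{H^{s,0}}\le C(s,T,\norm{\phi}_{H^{s,0}})$ for data of any size.

(b) The solution map has a unique continuous extension $H^{s,0}\to C([-T,T];H^{s,0})$.
\end{theorem}

\begin{theorem}\label{ill}
Let $s<-1/2$ and $T\ne0$. There are $\phi_N\in H^{\infty,0}$ such that $\phi_N\to0$ in $H^{s,0}$, while $S_T\phi_N$ converges in the sense of distributions to a nonzero limit.
\end{theorem}

For $s\ge0$ the solutions in Theorem \ref{main}(b) conserve the mass and satisfy the equation in the sense of distributions, by passage to the limit. As in \cite{Guo}, rough solutions are unique as limits of smoother ones. We make no claim of unconditional uniqueness.

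Unlike \cite{Guo,KSS}, we use integrability. After replacing $u(x,y,t)$ by $-6u(x,\sqrt3y,t)$, the equation reads
\begin{equation}\label{kp2}
u_t-6uu_x+u_{xxx}-3\partial_x^{-1}u_{yy}=0,
\end{equation}
and we work with this form from now on. It is the compatibility condition \cite{Dr} of
\begin{align}
i\psi_y&=-\psi_{xx}+u\psi,\label{laxy}\\
\psi_t&=-4\psi_{xxx}+6u\psi_x+3u_x\psi-3i(\partial_x^{-1}u_y)\psi.\label{laxt}
\end{align}
Inverse scattering for \eqref{laxy} has been carried out for small localized data \cite{Ma,Zh,DLP}. The low frequencies of a general $L^2$ function form a long range potential, and we do not try to invert them. Instead we write the datum as a dressing, in the sense of Zakharov and Shabat \cite{ZS}, of a band-limited function by a Hilbert--Schmidt operator. The band-limited function evolves by the known theory, and the operator evolves by unitary conjugation. This replaces frequency truncation in the Bona--Smith argument \cite{BS}. As in \cite{KV}, equicontinuity then upgrades convergence in a weak norm.

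The analytic input is a bilinear estimate for \eqref{laxy} that is global in $y$. It comes from an interaction Morawetz identity of the type introduced in \cite{CKSTT,PV}. Bounding the errors in such an identity by the bilinear norm itself follows an idea of Ifrim and Tataru \cite{IT}. The bisection in Section \ref{sec:dress} is modelled on Christ and Kiselev \cite{CK}.

\medskip
\noindent{\bf Notations.}

$\bullet$ From now on $H^s=H^{s,0}$ and $H^\infty=\bigcap_sH^s$. The usual Sobolev spaces are written $H^s(\R)$ and $H^s(\R^2)$.

$\bullet$ $\hat f$ is the unitary Fourier transform in $x$, and $D=-i\partial_x$. $P_{\le N}$ and $P_{>N}$ are the sharp cutoffs in $|\xi|$. For dyadic $N\ge2$ put $P_N=P_{\le N}-P_{\le N/2}$, and put $P_1=P_{\le1}$. Also $\tau_hf=f(\cdot+h)$ and $\Delta_h=\tau_h-1$, acting in $x$.

$\bullet$ $\norm{f}_{(\lambda)}=\norm{(\lambda^2+D^2)^{-1/4}f}_{L^2}$ and $\norm{f}_*=\norm{f}_{(1)}=\norm{f}_{H^{-1/2}}$. The map \eqref{scaling} is an isometry from $\norm{\cdot}_*$ to $\norm{\cdot}_{(\lambda)}$. A statement ``at scale $\lambda$'' is its image under this map.

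$\bullet$ $\HS$ is the space of Hilbert--Schmidt operators on $L^2(\R)$, identified with kernels $\Phi(x,x')$, with the scale-invariant norm $\norm{\cdot}$. $\FR$ is the span of the kernels $\psi(x)\overline{\varphi(x')}$ with $\psi,\varphi\in H^\infty(\R)$.

$\bullet$ We put $X=(x+x')/2$ and $r=x'-x$. Translations, Fourier transforms and multipliers act on kernels in the variable $X$. Thus $\tau_h$ acts on operators by conjugation.

$\bullet$ $Q_x$ is multiplication by $1_{(x,\infty)}$, and $\Pi_\pm$ is the projection in $\HS$ onto $\{\pm r\xi>0\}$.

$\bullet$ $\chi:\R\to[0,1]$ is smooth and even, with $\chi=0$ for $|\xi|\le1/2$ and $\chi=1$ for $|\xi|\ge1$.

\section{Bilinear estimates}\label{sec:bil}

For a complex potential $V\in H^\infty$, let $U_V(y,y')$ be the propagator of \eqref{laxy}, and let $U_V(y)=U_V(y,0)$. It preserves $H^\infty(\R)$ and satisfies $U_V^{-1}=U_{\bar V}^*$. A \emph{wave} for the pair $(V_1,V_2)$ is a function
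\[
\Phi(y)=U_{V_1}(y)\Phi(0)U_{V_2}(y)^*,\qquad\Phi(0)\in\HS.
\]
We write $\norm{\Phi}=\sup_y\norm{\Phi(y)}$. Its kernel solves
\begin{equation}\label{wave}
i\partial_y\Phi=2\partial_X\partial_r\Phi+W\Phi,\qquad W=V_1(x,y)-\overline{V_2(x',y)}.
\end{equation}
For trace class waves put $\rho_\Phi(x,y)=\Phi(x,x,y)$. In rank one this is a product $\psi\bar\varphi$ of two solutions. We prove estimates for $\Phi(0)\in\FR$, and they define $\partial_x\rho_\Phi$ for all waves by density. Note that the restriction of $\Phi$ to $r=r_0$ is a translate of $\rho_{\Phi'}$, where $\Phi'$ is a wave for $(V_1,\tau_{r_0}V_2)$.

If $W=0$, then $\hat\rho_\Phi(\xi,y)=\widehat{\Phi(0)}(\xi,2\xi y)$, so
\begin{equation}\label{free}
\norm{\sqrt{2|D|}\rho_\Phi}_{L^2}=\norm{\Phi}.
\end{equation}
Let $\Phi^0$ be the free wave that agrees with a given wave $\Phi$ at some point of an interval $I$. Duhamel's formula gives, with all norms taken over $y\in I$,
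\begin{equation}\label{duh}
\norm{\Phi-\Phi^0}+\norm{\sqrt{2|D|}(\rho_\Phi-\rho_{\Phi^0})}_{L^2}\le2\norm{W}_{L^1_yL^\infty}\norm{\Phi}.
\end{equation}
We say that a pair of real potentials has \emph{flux error} at most $\delta$ if, for all its waves, all $y_0$ and both signs,
\begin{equation}\label{flux}
\Big|\norm{\sqrt{2|D|}\chi(D)\rho_\Phi}_{L^2(\pm(y-y_0)>0)}^2-\norm{\Pi_\pm\chi(D)\Phi(y_0)}^2\Big|\le\delta\norm{\Phi}^2.
\end{equation}
The pair $(0,0)$ has flux error $0$. Finally, let
\[
\V^j_\ep=\{q+\partial_xf:\ q,f\in H^\infty,\ q\text{ real},\ \norm{q}_{H^j}+\norm{f}_{H^{j+1}}<\ep\}.
\]
The purpose of this section is the following estimate.

\begin{proposition}\label{smooth}
There is $\ep_1>0$ with the following properties.

(a) If $V_1,V_2\in\V^2_{\ep_1}$, then $\norm{U_{V_j}(y,y')}_\op\le2$ for all $y,y'$, and all waves satisfy $\norm{\partial_x\rho_\Phi}_*\les\norm{\Phi}$.

(b) If $q_1,q_2\in H^\infty$ are real and $\norm{q_j}_{H^2}\le\ep<\ep_1$, then $(q_1,q_2)$ has flux error $O(\ep)$.
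\end{proposition}

The proof rests on a multilinear lemma. For $\alpha\in\{0,2\}$ let
\[
[f]_\alpha^2=\int_0^1\norm{\Delta_hf}_{L^2}^2\frac{dh}{h^\alpha}.
\]
Then $[f]_0\sim\norm{\min(1,|D|)f}_{L^2}$ and $[f]_2\sim\norm{\partial_xf}_*$, and both control $\norm{\Delta_1f}_{L^2}$. Define
\[
F(\Phi_1,\dots,\Phi_n)(x,y)=\big(\Phi_1(y)Q_x\Phi_2(y)Q_x\cdots Q_x\Phi_n(y)\big)(x,x),
\]
so that $F(\Phi)=\rho_\Phi$. For $n\ge2$ and fixed $y$, the $L^1_x$ norm of this function is at most $\prod_j\norm{\Phi_j(y)}$.

\begin{lemma}\label{multi}
Let $I$ be an interval, and take all norms over $y\in I$. Let $\V\subset H^\infty$ be invariant under $x$-translations. Assume that $\norm{U_V(y,y')}_\op\le2$ for $V\in\V$ and $y,y'\in I$, and that $[\rho_\Phi]_\alpha\le a\norm{\Phi}$ for all waves with potentials in $\V$. Then any such waves satisfy
\[
[F(\Phi_1,\dots,\Phi_n)]_\alpha\les na\prod_{j=1}^n\norm{\Phi_j}.
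\]
The same holds with $1-Q_x$ in place of $Q_x$.
\end{lemma}

\begin{proof}
Let $\Y=L^2(\R\times I\times(0,1),h^{-\alpha}dx\,dy\,dh)$. We normalize all waves to have norm one and suppress $y$. By summing over components, the hypothesis extends, up to a constant, to waves whose kernels take values in a Hilbert space. Steps 1 and 2 apply to these as well.

\emph{Step 1: rows and columns.} Let $b(x)=\Phi(x,\cdot)$ and $c(z)=\Phi'(\cdot,z)$ for two waves $\Phi,\Phi'$. Undo the propagators in the two dotted variables. This changes norms by a bounded factor, and it turns $b(x)\otimes c(z)$ into a vector-valued wave in the variables $(x,z)$. Hence
\[
e_h(x)=\sqrt2\,\norm{b(x+h)\otimes c(x+h)-b(x)\otimes c(x)}
\]
satisfies $\norm{e}_\Y+\norm{e_1}_{L^2}\les a$. The tensor in this formula has rank at most two, so its trace norm is at most $e_h(x)$. Therefore
\begin{equation}\label{ranktwo}
|A(b(x+h),c(x+h))-A(b(x),c(x))|\le\norm{A}_\op e_h(x)
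\end{equation}
for every bounded bilinear form $A$. The form may depend on $x,y,h$ in any way.

\emph{Step 2: mass near the diagonal.} Let $p(x,z)=|\Phi(x,z)|^2$. We claim that
\begin{equation}\label{nu}
\nu_h(x)=\int_x^{x+h}p(x,z)\,dz\quad\text{satisfies}\quad\norm{\nu}_\Y\les a.
\end{equation}
Apply \eqref{ranktwo} to $\Phi$ and $\Phi^*$ in both orders, with $A$ given by multiplication by a sign. With $e_h$ now denoting the sum of two functions from Step 1, we get
\begin{equation}\label{slide}
\int|p(x+h,z)-p(x,z)|\,dz+\int|p(z,x+h)-p(z,x)|\,dz\le e_h(x).
\end{equation}
Let $\sigma_h(x)$ be the integral of $p$ over $[x,x+h]^2$, and let $E_h(x)=\int_x^{x+h}e_h$. A square of side $2h$ consists of four translates of a square of side $h$, so \eqref{slide} gives
\[
|\sigma_{2h}-4\sigma_h|\le4E_h,\qquad\nu_h\le\frac{\sigma_h}h+\frac1h\int_0^he_{h'}\,dh'.
\]
Iterating the first inequality, we find
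\[
\nu_h\le4h(\sigma_1+E_1)+\sum_{j\ge0,\ 2^jh\le1}2^{-j}\frac{E_{2^jh}}{2^jh}+\frac1h\int_0^he_{h'}\,dh'.
\]
The $j$-th term of the sum has $\Y$ norm at most $2^{-j/2}\norm{e}_\Y$. Hardy's inequality bounds the last term. It remains to show that $\norm{\sigma_1}_{L^2}\les a$.

Let $d(x)$ be the $L^2$ norm of $\Delta_1\Phi$ on $[x,x+1]^2$. Then $d\le2$. The hypothesis, applied on each line $r=r_0$ with $|r_0|\le1$, gives $\norm{d}_{L^2}\les a$. The maximal operator $\M f(x)=\sup_{J\ge1}J^{-1}\sum_{0\le i<J}|f(x+i)|$ is bounded on $L^2$. For integers $0\le k<J$ we have
\[
\sigma_1(x)^{1/2}\le\sigma_1(x+k)^{1/2}+J\M d(x).
\]
On one of the strips $[x+j,x+j+1]\times\R$, $0\le j<J$, the integral of $p$ is at most $1/J$. Slide the $J$ squares $[x+k,x+k+1]^2$ into this strip by unit steps in the first variable. Their ranges in the second variable are disjoint, so \eqref{slide} gives
\[
\sum_{0\le k<J}\sigma_1(x+k)\le J^{-1}+J\M E_1(x).
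\]
Thus $\sigma_1\les J^2(\M d)^2+J^{-2}+\M E_1$. Optimizing in $J$ gives $\sigma_1\les\M d+\M E_1$, and \eqref{nu} follows.

\emph{Step 3: conclusion.} For $n\ge2$ we have $F(x)=A_x(b(x),c(x))$, where $b$ is the row of $\Phi_1$, $c$ is the column of $\Phi_n$, and $A_x$ is the form of the contraction $Q_x\Phi_2\cdots\Phi_{n-1}Q_x$. By \eqref{ranktwo},
\[
|\Delta_hF(x)|\le e_h(x)+|(A_{x+h}-A_x)(b(x),c(x))|.
\]
Change the factors $Q_x$ into $Q_{x+h}$ one at a time. This produces $n-1$ terms, each bounded by $\int_x^{x+h}L(x,z)R(x,z)\,dz$. Here $L$ is $|\Phi_1(x,z)|$ or $\norm{b(x)}\norm{\Phi_j(\cdot,z)}$, and $R$ is $|\Phi_n(z,x)|$ or $\norm{\Phi_{j+1}(z,\cdot)}\norm{c(x)}$. As in Step 1, each of these is comparable to the modulus of a scalar or vector-valued wave in $(x,z)$. Since $2LR\le L^2+R^2$, the lemma follows from \eqref{nu}. The proof for $1-Q_x$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
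Let $m(D)=\int\kappa(z)\tau_z\,dz$ be a multiplier with real bounded symbol, and let $\Theta=1_{\pm r>0}\,m(D)$. By \eqref{wave},
\begin{equation}\label{mor}
\frac d{dy}\langle\Theta\Phi,\Phi\rangle=\mp2\int\xi m(\xi)|\hat\rho_\Phi|^2d\xi+\mathcal E,\qquad\mathcal E=2\operatorname{Im}\langle\Theta W\Phi,\Phi\rangle.
\end{equation}
Suppose that $V_j=q_j+\partial_xf_j$ belong to a family that satisfies the hypotheses of Lemma \ref{multi} on $I$ with $\alpha=0$. The contribution of $f_1$ to $\mathcal E$ is an integral against $\kappa(z)\,dz$ of terms $\int\partial_xf_1\,F(\Phi,\tau_{-z}\Phi^*)\,dx$, with $Q_x$ or $1-Q_x$ in the definition of $F$. The contribution of $f_2$ is similar, with the two factors exchanged. The real potentials contribute only through
\[
[m(D),q_j]=\int\kappa(z)(\Delta_zq_j)\tau_z\,dz,\qquad\Delta_zq_j=\partial_x\int_0^z\tau_\theta q_j\,d\theta,
\]
which gives terms of the same type. Since $|\iint\partial_xf\,F|\les\norm{f}_{H^1}[F]_0$, Lemma \ref{multi} yields, for every subinterval $I'\subset I$,
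\begin{equation}\label{err}
\Big|\int_{I'}\mathcal E\,dy\Big|\les a\norm{\Phi}^2\sum_{j=1}^2\big(\norm{z\kappa}_{L^1}\norm{q_j}_{H^1}+\norm{\kappa}_{L^1}\norm{f_j}_{H^1}\big).
\end{equation}
The term with $\norm{\kappa}_{L^1}$ is absent when $f_j=0$.

(a) We first work in $\V^1_\ep$ with $\ep$ small. Let $\ell(Y)$ be the supremum of $\norm{U_V(y,y')}_\op$ over this class and over $|y-y'|\le Y$. Since $H^1\subset L^2_yL^\infty_x$, we have $\ell(Y)\le2$ for small $Y$. Assume that $\ell(Y)\le2$, and let $a$ be the best constant in $[\rho_\Phi]_0\le a\norm{\Phi}$ on intervals of length $Y$. It is finite by \eqref{duh}.

Take $m=N\xi/(N^2+\xi^2)$ with $N\ge1$. Then $|\kappa(z)|=\frac N2e^{-N|z|}$, and \eqref{mor}, \eqref{err} give
\begin{equation}\label{single}
\int_I\int\frac{N\xi^2}{N^2+\xi^2}|\hat\rho_\Phi|^2\,d\xi\,dy\les(1+\ep a)\norm{\Phi}^2.
\end{equation}
For $N=1$ this says $a^2\les1+\ep a$, so $a\les1$. Solutions of \eqref{laxy} satisfy
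\[
\frac d{dy}\norm{\psi}_{L^2_x}^2=2\int\operatorname{Im}(\partial_xf)|\psi|^2dx,
\]
and therefore $\ell(Y)^2\le1+C\ep\le2$. Thus $\ell(2Y)\le\ell(Y)^2\le2$. By induction $\ell(Y)\le2$ for all $Y$, and \eqref{single} holds on $\R$ with $a\les1$.

It remains to sum over $N$. For $V=(V_1,V_2)$ let $\Lambda^V$ be the map $\Phi(0)\mapsto\partial_x\rho_\Phi$. By \eqref{single}, the operators $P_N\Lambda^V:\HS\to H^{-1/2}$ are uniformly bounded for $V_j\in\V^1_\ep$. By the Dyson series they depend holomorphically on $(V_1,\overline{V_2})$. Put $\ep_1=\ep/2$. If $V_j\in\V^2_{\ep_1}$, then $\tau_\theta V_j=V_j+\partial_x\int_0^\theta\tau_zV_j\,dz$, and the integral has $H^2$ norm at most $\ep_1|\theta|$. Cauchy's estimate gives $\norm{P_N(\Lambda^{\tau_\theta V}-\Lambda^V)}_\op\les|\theta|$. Since $\tau_\theta\Lambda^V=\Lambda^{\tau_\theta V}\tau_\theta$, it follows that
\[
\norm{P_N(\partial_x\Lambda^V-\Lambda^V\partial_X)}_\op\les1.
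\]
Hence $\norm{P_N\Lambda^VP_M}_\op\les\min(N/M,M/N)$, and Schur's test proves (a).

(b) Let $\norm{\Phi}=1$ and $\ep>0$. For $R\ge0$ put
\[
M_R(y)=\iint_{r\operatorname{sgn}\xi>R}\chi(\xi)^2|\hat\Phi(\xi,r,y)|^2\,dr\,d\xi.
\]
For $m=\chi^21_{\pm\xi>0}$ the function $z\kappa$ is Schwartz. Apply \eqref{mor} and \eqref{err} with these two symbols to the pairs $(q_1,\tau_{\pm R}q_2)$. For $y>y_0$ we get
\[
M_R(y_0)-M_R(y)=2\int_{y_0}^y\int|\xi|\chi^2|\hat\Phi(\xi,R\operatorname{sgn}\xi,y')|^2\,d\xi\,dy'+O(\ep),
\]
uniformly in $R$. Choose $R$ with $M_R(y_0)\le\ep$. Then $M_R(y)\les\ep$ for all $y>y_0$. By (a), applied on the lines $r=r_0$ with $|r_0|\le R$, the function $M_0-M_R$ is integrable in $y$. Hence $\liminf_{y\to\infty}M_0(y)\les\ep$. The identity with $R=0$ now gives \eqref{flux} with the upper sign. The lower sign is symmetric.
\end{proof}

\section{The dressing transformation}\label{sec:dress}

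For self-adjoint $B\in\HS$ with $\norm{B}\le1/10$ define
\[
K_B(x,x')=\sum_{n\ge1}(-1)^n\big((BQ_x)^n\big)(x,x').
\]
This kernel vanishes for $x'<x$, and the kernel of $(1+K_B)(1+B)-1$ vanishes for $x'>x$. Estimating row by row, we see that $\norm{K_B}\le2\norm{B}$ and that $K_B$ is Lipschitz in $B$. For trace class $\Phi$, expanding the series gives
\begin{equation}\label{conj}
\rho_{(1+K_{B_1})\Phi(1+K_{B_2})^*}=\sum_{i,j\ge0}(-1)^{i+j}F(\underbrace{B_1,\dots,B_1}_i,\Phi,\underbrace{B_2,\dots,B_2}_j).
\end{equation}

Given $u\in H^\infty$, we identify $B\in\HS$ with the wave $B(y)=U_u(y)BU_u(y)^{-1}$ and put
\[
\Lambda_n^u(B_1,\dots,B_n)=2(-1)^{n-1}\partial_xF(B_1,\dots,B_n).
\]
For real $u$, and $B$ as above, the \emph{dressing} of $u$ by $B$ is the real distribution
\[
\Dr(u,B)=u+\sum_{n\ge1}\Lambda_n^u(B,\dots,B).
\]
By \eqref{duh}, the translates of finitely many real potentials in $H^\infty$ satisfy the hypotheses of Lemma \ref{multi} on every bounded interval $I$. So the series converges in $L^2(I;H^{-1/2}(\R))$, and its sum is continuous in $B$.

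If $B\in\FR$, we write $B(y)=\psi Z\psi^*$, where $\psi$ is a row of orthonormal solutions of \eqref{laxy} and $Z$ is a constant Hermitian matrix. With $G=\int_x^\infty\psi^*\psi$ we have
\begin{equation}\label{det}
\begin{gathered}
K_B(x,x')=-\psi(x)(1+ZG(x))^{-1}Z\psi(x')^*\quad(x'\ge x),\\
\Dr(u,B)=u-2\partial_x\big(K_B(x,x)\big)=u-2\partial_x^2\log\det(1+ZG).
\end{gathered}
\end{equation}
We call a solution of \eqref{kp2} \emph{regular} if $u$ and $\partial_x^{-1}u$ belong to $C(\R;H^\infty(\R^2))$. The next lemma is classical \cite{ZS,MS}, and we recall its proof.

\begin{lemma}\label{darboux}
Let $B\in\FR$ and $\tilde u=\Dr(u,B)$. Then $1+K_B$ maps solutions of \eqref{laxy} with potential $u$ to solutions with potential $\tilde u$. If $u$ is a regular solution and $\psi$ also solves \eqref{laxt}, then $\tilde u$ is a classical solution of $(\tilde u_t-6\tilde u\tilde u_x+\tilde u_{xxx})_x=3\tilde u_{yy}$.
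\end{lemma}

\begin{proof}
Write \eqref{laxy} or \eqref{laxt} as $L\psi=0$, where $L=\partial_y-P$ or $L=\partial_t-P$. Since $P$ is skew-adjoint, $L$ commutes with $B$. Let $\tilde L$ be obtained by replacing $u$ with $\tilde u$, and $\partial_x^{-1}u_y$ with a function $v$. After integration by parts, $R=\tilde L(1+K_B)-(1+K_B)L$ is the sum of a differential operator in $x$ and an integral operator supported in $x'\ge x$. The relation $\tilde u=u-2\partial_x(K_B(x,x))$ removes the differential part in the first case. In the second case it leaves a term of order zero, which we remove by the choice of $v$.

Now $R(1+B)=\tilde L(1+K_B)(1+B)-(1+K_B)(1+B)L$ has kernel zero for $x'>x$. This says that $R(x,\cdot)(1+Q_xBQ_x)=0$, so $R=0$. For a regular solution the two operators $L$ commute, and hence so do the two operators $\tilde L$. This means that $v_x=\tilde u_y$ and $\tilde u_t-6\tilde u\tilde u_x+\tilde u_{xxx}=3v_y$.
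\end{proof}

Solutions $\psi,\varphi$ of \eqref{laxy} with real potentials $u,v$ satisfy
\begin{equation}\label{two}
\langle\psi,\varphi\rangle\Big|_0^y=-i\int_0^y\int(u-v)\psi\bar\varphi\,dx\,dy'.
\end{equation}

\begin{lemma}\label{inverse}
Let $u,q\in H^\infty$ be real, with $q=\Dr(u,B)$ and $\norm{B}\le1/20$. Put $K(y)=K_{B(y)}$. Then
\[
(1+K(y))U_u(y)=U_q(y)(1+K(0)).
\]
Moreover $\tilde B=-(1+K)B(1+K)^*$ is a wave for $(q,q)$, and $u=\Dr(q,\tilde B)$.
\end{lemma}

\begin{proof}
We work on a bounded interval $I$. Let $B_k\to B$ with $B_k\in\FR$ self-adjoint, and let $\psi,\varphi$ be solutions for $u,q$ with data in $H^\infty(\R)$. Then $\psi_k=(1+K_{B_k})\psi$ is a solution for $q_k=\Dr(u,B_k)$, and $q_k\to q$ in $L^2(I;H^{-1/2}(\R))$. The products $\psi_k\bar\varphi$ are bounded in $L^\infty_yL^1_x$. By \eqref{conj} and Lemma \ref{multi} they are bounded in $[\,\cdot\,]_2$ as well, hence in $L^2(I;H^{1/2}(\R))$. Letting $k\to\infty$ in \eqref{two}, we see that $\langle(1+K)\psi,\varphi\rangle$ is constant. This is the first assertion, and it implies that $\tilde B$ is a wave.

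Now fix $y$, and suppose first that $B=\psi Z\psi^*\in\FR$. Then $\tilde B=-\tilde\psi Z\tilde\psi^*$ with $\tilde\psi=\psi(1+ZG)^{-1}$. Differentiation shows that $\tilde G=\int_x^\infty\tilde\psi^*\tilde\psi$ equals $G(1+ZG)^{-1}$. Thus $1-Z\tilde G=(1+ZG)^{-1}$. Applying $\partial_x\log\det$, we get
\[
\rho_{B+\tilde B}+\sum_{n\ge2}(-1)^{n-1}\big(F(\underbrace{B,\dots,B}_n)+F(\underbrace{\tilde B,\dots,\tilde B}_n)\big)=0.
\]
The operator $B+\tilde B$ depends continuously on $B\in\HS$ in the trace norm, so this identity holds in $L^1_x$ for general $B$. Also $\partial_x\rho_{B+\tilde B}=\partial_x\rho_B+\partial_x\rho_{\tilde B}$, as one sees by approximating the two waves by $B_k$ and $-(1+K)B_k(1+K)^*$. Differentiating the identity therefore gives $\Dr(u,B)-u+\Dr(q,\tilde B)-q=0$.
\end{proof}

We can now treat potentials that are small only in the critical norm. Let
\[
\mathcal J=\sqrt{2|D|}\,P_{>1}(2\partial_x)^{-1},\qquad\T_u=\mathcal J\Lambda_1^u.
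\]
Thus $\mathcal J$ maps $H^{-1/2}$ boundedly to $P_{>1}L^2$, and $\T_uB=\sqrt{2|D|}P_{>1}\rho_B$. The formula for free waves shows that $\T_0\T_0^*=1$ on $P_{>1}L^2$.

\begin{proposition}\label{rough}
There is $\ep_0>0$ such that the following holds for real $u,u_1,u_2\in H^\infty$ whose norms $\norm{\cdot}_*$ are at most $\ep\le\ep_0$.

(a) The waves for $(u_1,u_2)$ satisfy $\norm{\partial_x\rho_\Phi}_*\les\norm{\Phi}$, and the flux error is $O(\ep)$. Consequently $\Lambda_n^u:\HS^n\to H^{-1/2}$ has norm $O(n)$.

(b) $\norm{\T_u\T_u^*-1}_\op\le1/4$.

(c) There is a self-adjoint $B$ with $\norm{B}\les\norm{P_{>1}u}_*$ such that $\Gamma u:=\Dr(u,B)$ satisfies $P_{>1}\Gamma u=0$.
\end{proposition}

\begin{proof}
Fix $a_0$ such that $[\rho_\Phi]_2\le a_0\norm{\Phi}$ in Proposition \ref{smooth}(a). Let $a$ be the best constant in this inequality on $\R$ for the family of all translates of $u_1,u_2$.

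\emph{Step 1: improving the constants.} Assume that $a\le4a_0$ and that $u_1,u_2$ satisfy (b). We show that they satisfy (c), that $a\le2a_0$, and that every pair in the family has flux error $O(\ep)$.

Let $u$ be $u_1$ or $u_2$. By Lemma \ref{multi}, $\Lambda_n^u$ has norm $O(n)$. We look for $B=\T_u^*g$ with $g\in P_{>1}L^2$ real. Such a $B$ is self-adjoint, because $\T_u(\Phi^*)=\overline{\T_u\Phi}$. The equation $\mathcal J\Dr(u,B)=0$ reads
\begin{equation}\label{fix}
g=(1-\T_u\T_u^*)g-\mathcal Ju-\mathcal J\sum_{n\ge2}\Lambda_n^u(\T_u^*g,\dots,\T_u^*g).
\end{equation}
If $\ep_0$ is small, the right side is a contraction with constant $1/2$ on a ball of small fixed radius. Its fixed point has norm at most $2\norm{\mathcal Ju}_{L^2}$. This proves (c) and defines $\Gamma$.

Write $q_j=\Gamma u_j=\Dr(u_j,B_j)$. Then $\norm{q_j}_{H^2}\les\norm{q_j}_*\les\ep$. If $\Phi$ is a wave for $(u_1,u_2)$, then $\Phi'=(1+K_{B_1})\Phi(1+K_{B_2})^*$ is a wave for $(q_1,q_2)$, by Lemma \ref{inverse}. By \eqref{conj} and Lemma \ref{multi},
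\[
\norm{\Phi'-\Phi}+[\rho_{\Phi'}-\rho_\Phi]_2\les\ep\norm{\Phi}.
\]
The same argument applies to every pair in the family. Proposition \ref{smooth} for $\Phi'$ now gives $a\le a_0+C\ep\le2a_0$ and flux error $O(\ep)$.

\emph{Step 2: bisection.} We verify the assumptions of Step 1. Suppose first that $u_1,u_2$ vanish for large $|y|$. Bisect $\R$ repeatedly with respect to the measure $\sum_j\norm{u_j(\cdot,y)}^2_{H^{-1/2}(\R)}dy$. For an interval $I$ of generation $l$ we have $\norm{1_I(y)u_j}_*\les2^{-l/2}\ep$. By absolute continuity, there is a generation $l_0$ in which $\norm{1_Iu_j}_{L^1_yL^\infty_x}\le\ep$ for every $I$. For these potentials \eqref{duh} gives $a\le2a_0$, flux error $O(\ep)$, and $\norm{\T\T^*-1}_\op\les\ep$.

We now go up one generation at a time. Let $I$ be split at $y_0$. Assume that the potentials belonging to its two halves have $a\le2a_0$, flux error at most $\delta$, and $\norm{\T\T^*-1}_\op\le\beta$. On each side of $y_0$, the potential $1_Iu_j$ agrees with that of one half. So $a\le4a_0$ for $I$. Let $\T=\T_{1_Iu_j}$ and $\T_\pm=1_{\pm(y-y_0)>0}\T$. We may parametrize waves by their values at $y_0$, since this does not change $\T\T^*$. The diagonal blocks $\T_\pm\T_\pm^*$ are within $\beta$ of the identity. By \eqref{flux}, $\norm{\T_\pm\Pi_\mp}_\op\le\sqrt\delta$. Hence the off-diagonal block
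\[
\T_+\T_-^*=(\T_+\Pi_-)\T_-^*+\T_+(\T_-\Pi_+)^*
\]
has norm $O(\sqrt\delta)$, and $\norm{\T\T^*-1}_\op\le\beta+C\sqrt\delta$.

As long as this is at most $1/4$, Step 1 restores $a\le2a_0$ for $I$, and gives flux error $O(2^{-l/2}\ep)$ if $I$ has generation $l$. The total accumulated in $\beta$ is at most
\[
C\ep+C\sqrt\ep+C\sum_{l\ge0}(2^{-l/2}\ep)^{1/2}\les\sqrt\ep,
\]
independently of $l_0$. So for small $\ep_0$ the induction reaches $I=\R$.

For general $u_j$, apply this to $1_{|y|\le Y}u_j$, restrict the bounds to $|y|\le Y$, and let $Y\to\infty$. This gives $a\le2a_0$ and (b). Step 1 gives the rest.
\end{proof}

\begin{lemma}\label{cont}
Let $u_k\in H^\infty$ be real, with $\norm{u_k}_*\le\ep_0$, and suppose that $u_k\to u$ in $H^{-1/2}$. Then $\Lambda_n^{u_k}(B_1,\dots,B_n)$ converges in $H^{-1/2}$ for all $B_j\in\HS$, and so does $\Gamma u_k$.
\end{lemma}

If $u\in H^\infty$, interlacing the sequence with $u$ shows that the limits are $\Lambda_n^u(B_1,\dots,B_n)$ and $\Gamma u$.

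\begin{proof}
By \eqref{two} and Proposition \ref{rough}(a), any two potentials $v,v'$ as in that proposition satisfy
\[
\norm{U_v(y)-U_{v'}(y)}_\op\les\norm{P_{>1}(v-v')}_*+|y|^{1/2}\norm{P_{\le1}(v-v')}_*.
\]
So $U_{u_k}(y)$ converges in norm, locally uniformly in $y$. As $N\to\infty$, the operators $U_{P_{\le N}u}(y)$ converge to the same limit uniformly on $\R$.

\emph{Step 1: the linear term.} Fix $r_0\in\R$ and $\Phi(0)$ of norm one. Let $\Phi^k$ be the wave for $(u_k,\tau_{r_0}u_k)$, let $\rho^k=\rho_{\Phi^k}$, and let $\Phi^\infty=\lim\Phi^k$. We claim that $\partial_x\rho^k$ converges in $H^{-1/2}$. By the uniform bound we may take $\Phi(0)\in\FR$. Then $\rho^k$ converges in $L^1_x$, locally uniformly in $y$. So $1_{|y|\le Y}P_{\le N}\partial_x\rho^k$ converges in $L^2$ for all $Y,N$. Proposition \ref{rough}(a) at scale $N$ gives
\[
\norm{P_{>N}\partial_x\rho^k}_*^2\les\norm{\chi(D/N)\Phi(0)}^2+\norm{u_k}_{(N)},
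\]
which tends to zero as $N\to\infty$, uniformly in $k$.

For the region $y>Y$, fix $\lambda<1$. Then $\eta(Y)=\sup_k\norm{1_{y>Y}u_k}_{(\lambda)}$ tends to zero as $Y\to\infty$. Apply Proposition \ref{rough}(a) at scale $\lambda$ to the truncated potentials, using the first assertion for $|\xi|\le\lambda$ and \eqref{flux} for $|\xi|>\lambda$. For large $Y$ we get
\[
\norm{1_{y>Y}\partial_x\rho^k}_*^2\les\lambda+\norm{\Pi_+\chi(D/\lambda)\Phi^k(Y)}^2+\eta(Y).
\]
For a fixed wave $\Phi$ as in Proposition \ref{rough}, the opposite inequality in \eqref{flux} shows in the same way that $\Pi_+\chi(D/\lambda)\Phi(Y)\to0$ as $Y\to\infty$. This property passes to $\Phi^\infty$, which is a uniform limit of such waves. Now let $k\to\infty$, then $Y\to\infty$, then $\lambda\to0$. The region $y<-Y$ is symmetric, and the claim follows.

\emph{Step 2: the terms $n\ge2$.} The functions $\Delta_hF$ converge locally in measure in $(x,y,h)$. The proof of Lemma \ref{multi} bounds them pointwise by majorants built from functions $e$ and $d$ through summable series, averages and $\M$. These are bounded sublinear operations. By Step 1, summed over components and integrated in $r_0$, the functions $e$ converge in $\Y$ and the functions $e_1,d$ converge in $L^2$. So the majorants converge in $\Y$. By the generalized dominated convergence theorem, so do the functions $\Delta_hF$.

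\emph{Step 3: the adjoint.} Let $g\in C_c^\infty(\R^2)$, let $\Phi$ be a wave of norm one for $(u_k,u_k)$, and put $\gamma(r)=\iint g\,\partial_X\Phi\,dX\,dy$. By \eqref{wave},
\[
2\gamma'(r)=-\iint(ig_y+Wg)\Phi\,dX\,dy.
\]
For each $r$, the factor $ig_y+Wg$ is bounded in $H^{-1/2}$ and is supported in a fixed bounded $y$-interval $I$. By Proposition \ref{rough}(a), $\Phi$ is bounded in $L^2((0,1)_r\times I;H^{1/2}(\R))$. Hence $\norm{\gamma'}_{L^2(0,1)}\le C_g$, and
\[
\Big|\gamma(0)-\frac1\delta\int_0^\delta\gamma\,dr\Big|\le C_g\delta^{1/2}.
\]
For fixed $\delta$ the average converges as $k\to\infty$, uniformly over $\norm{\Phi(0)}=1$, because the propagators converge in norm. So the same holds for $\gamma(0)$. By density, $(\Lambda_1^{u_k})^*$ converges strongly, and hence so does $\T_{u_k}^*$.

It follows that the right side of \eqref{fix} converges for each $g$. The contractions are uniform, so their fixed points converge. Therefore $\Gamma u_k$ converges.
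\end{proof}

\section{Proof of Theorem \ref{main}}

We use two facts about smooth solutions.

\begin{proposition}[\cite{GPW,GM,IKT}]\label{known}
(a) Let $s\ge1$ and $\phi\in H^s$. There is a solution in $C([-T,T];H^s)$ with $T=T(\norm{\phi}_{H^1})$. Its norm is bounded in terms of $\norm{\phi}_{H^s}$, it depends continuously on $\phi$, and it is unique in $L^\infty([-T,T];H^1)$.

(b) If the Fourier transform of $\phi$ in $(x,y)$ belongs to $C_c^\infty(\{\xi\ne0\})$, then the solution is global and regular, and it conserves the mass.
\end{proposition}

For (b), Theorem 1.1 of \cite{IKT} gives a global solution with conserved mass and with $u,\partial_x^{-1}u_y\in C(\R;H^\infty)$. Given these bounds, the usual energy inequalities for $\partial_y^mu$, $m=2,3,\dots$, are linear in the highest norm, and Duhamel's formula then controls $\partial_x^{-1}u$. By approximation, all solutions in (a) conserve the mass.

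We first compare the regularity of $B$ with that of the dressed function. For $0<h\le1$ put
\[
|B|_{k,h}=\norm{\Delta_h^kB}+h^k\norm{B}.
\]

\begin{lemma}\label{tame}
Let $k\ge1$, and let $q\in H^\infty$ be real, with $\norm{q}_*\le\ep_0$ and $\norm{q}_{H^{k+2}}\le R$. Let $B$ be self-adjoint with $\norm{B}\le1/10$, and put $w=\Dr(q,B)-q$. There are constants $C,c>0$, depending only on $k$ and $R$, such that:

(a) $\norm{\Delta_h^jU_q(y)}_\op\le Ch^j$ for $j\le k$ and all $y$;

(b) $\norm{\Delta_h^kw}_*\le C|B|_{k,h}$;

(c) if $\norm{B}\le c$, then $|B|_{k,h}\le C(\norm{\Delta_h^kw}_*+h^k\norm{B})$.
\end{lemma}

\begin{proof}
We claim that, for $j\le k$,
\begin{equation}\label{deriv}
\norm{\partial_\theta^jU_{\tau_\theta q}(y)}_\op\le C,\qquad\norm{\partial_\theta^j\Lambda_n^{\tau_\theta q}}_{\HS^n\to H^{-1/2}}\le Cn4^n.
\end{equation}
A rescaling that depends only on $R$ reduces this to the case $\norm{q}_{H^2}<\ep_1/2$. Then $U_{q+\partial_xf}(y)$ and $\Lambda_n^{q+\partial_xf}$ are holomorphic in $f$ for $\norm{f}_{H^3}<\ep_1/2$. By Proposition \ref{smooth}(a) and Lemma \ref{multi}, their norms are at most $2$ and $Cn4^n$. We have $\tau_\theta q=q+\partial_xf(\theta)$ with $f(\theta)=\int_0^\theta\tau_zq\,dz$, and the first $k$ derivatives of $f(\theta)$ are bounded in $H^3$. Cauchy's estimates and the chain rule give \eqref{deriv} at $\theta=0$, and translation invariance gives it for all $\theta$. Part (a) follows.

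Next apply the Leibniz rule for differences to
\[
\tau_\theta\Lambda_n^q(B,\dots,B)=\Lambda_n^{\tau_\theta q}(\tau_\theta B,\dots,\tau_\theta B).
\]
The $k$-th difference is a sum of $(n+1)^k$ terms. Each is bounded by $Cn4^nh^{j_0}\prod_{i=1}^n\norm{\Delta_h^{j_i}B}$, where $j_0+\dots+j_n=k$. For $n=1$, the term with $j_0=0$ can be taken to be $\Lambda_1^q\Delta_h^kB$. By Plancherel's theorem and H\"older's inequality, $j\mapsto\norm{\Delta_h^jB}$ is logarithmically convex. So the product is at most $\norm{B}^{n-1}\norm{\Delta_h^{k-j_0}B}$, and
\[
h^j\norm{\Delta_h^{k-j}B}\le\eta\norm{\Delta_h^kB}+C_\eta h^k\norm{B}\qquad(1\le j\le k,\ \eta>0).
\]
Summing in $n$, we obtain for every $\eta>0$
\[
\norm{\Delta_h^kw-\Lambda_1^q\Delta_h^kB}_*\le(\eta+C\norm{B})|B|_{k,h}+C_\eta h^k\norm{B}.
\]
This gives (b). Adding the two cases of \eqref{flux}, and decreasing $\ep_0$ if necessary, we have $\norm{\Phi}\les\norm{\Lambda_1^q\Phi}_*+\norm{P_{\le1}\Phi}$ for all $\Phi\in\HS$. Taking $\Phi=\Delta_h^kB$ and absorbing the small terms gives (c).
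\end{proof}

The next proposition propagates a dressing in time.

\begin{proposition}\label{evol}
Let $k\ge2$. Let $q\in C([-T,T];H^\infty)$ be a solution with $\sup_t\norm{q(t)}_*<\ep_0$ and $\sup_t\norm{q(t)}_{H^{k+2}}<R$. Let $B$ be self-adjoint, with $\norm{B}<1/10$ and $\partial_X^kB\in\HS$. Then the $H^1$ solution $u$ with datum $\Dr(q(0),B)$ exists on $[-T,T]$, and
\begin{equation}\label{compare}
\norm{u(t)-q(t)}_*\les\norm{B},\qquad\norm{\Delta_h^k(u(t)-q(t))}_*\le C(k,R)|B|_{k,h}.
\end{equation}
The constant in the first inequality is absolute.
\end{proposition}

\begin{proof}
Suppose first that $q$ is regular and $B\in\FR$. For fixed $y$, let $\Psi(y,t)$ be the propagator of \eqref{laxt} with potential $q$. It is unitary and preserves $H^\infty(\R)$. The compatibility of \eqref{laxy} and \eqref{laxt} gives
\[
\Psi(0,t)=U_{q(t)}(y)^*\,\Psi(y,t)\,U_{q(0)}(y).
\]
As $y\to\infty$, the functions $q,q_x,\partial_x^{-1}q_y$ tend to zero uniformly for $x\in\R$ and $|t|\le T$. By Duhamel's formula, $\Psi(y,t)-e^{-4t\partial_x^3}$ then tends to zero as an operator from $H^1(\R)$ to $L^2(\R)$. By Lemma \ref{tame}(a), $U_{q(0)}(y)$ is bounded on $H^1(\R)$ uniformly in $y$. Hence
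\[
\Psi(0,t)=\lim_{y\to\infty}U_{q(t)}(y)^*e^{-4t\partial_x^3}U_{q(0)}(y)
\]
in the strong topology. The middle factor commutes with translations, so Lemma \ref{tame}(a) gives $\norm{\Delta_h^j\Psi(0,t)}_\op\le C(k,R)h^j$ for $j\le k$. Thus $B_t=\Psi(0,t)B\Psi(0,t)^*$ satisfies
\[
\norm{B_t}=\norm{B},\qquad|B_t|_{k,h}\le C(k,R)|B|_{k,h}.
\]
By Lemma \ref{darboux}, $u(t)=\Dr(q(t),B_t)$ is a classical solution. Proposition \ref{rough}(a) and Lemma \ref{tame}(b) give \eqref{compare}. In particular $u$ is bounded in $H^{k-1/2}\subset H^1$, so it is the solution of Proposition \ref{known}(a).

In general, approximate $q(0)$ in $H^{k+2}$ by data as in Proposition \ref{known}(b). The corresponding regular solutions $q_n$ converge to $q$ in $C([-T,T];H^{k+2})$. Approximate $B$, in the norm $\norm{B}+\norm{\partial_X^kB}$, by self-adjoint $B_n\in\FR$. The resulting solutions $u_n$ are bounded in $H^{k-1/2}$ on $[-T,T]$. By Lemma \ref{cont}, $u_n(0)\to\Dr(q(0),B)$ in $H^{-1/2}$, and hence in $H^1$. By Proposition \ref{known}(a), $u$ exists on $[-T,T]$ and $u_n\to u$ in $C([-T,T];H^1)$. The bounds pass to the limit.
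\end{proof}

\begin{proposition}\label{apriori}
All solutions with data in $H^\infty$ are global. For each $k\ge2$ there is $\delta_k>0$ such that, if $\phi\in H^\infty$ and $\norm{\phi}_*\le\delta_k$, then
\begin{gather}
\sup_{t\in\R}\norm{S_t\phi}_*\les\norm{\phi}_*,\label{ap1}\\
\sup_{|t|\le T}\norm{\Delta_h^kS_t\phi}_*\le C(k,T)\big(\norm{\Delta_h^k\phi}_*+h^k\big),\qquad0<h\le1.\label{ap2}
\end{gather}
\end{proposition}

\begin{proof}
Let $q_0=\Gamma\phi$. It has frequencies $|\xi|\le1$, so $\norm{q_0}_{L^2}\les\norm{\phi}_*$, and $\norm{q_0}_{H^{k+2}}\le1$ if $\delta_k$ is small. By Lemma \ref{inverse}, $\phi=\Dr(q_0,B)$ with $\norm{B}\les\norm{P_{>1}\phi}_*$. Lemma \ref{tame}(c) gives
\begin{equation}\label{regB}
|B|_{k,h}\le C_k\big(\norm{\Delta_h^k\phi}_*+h^k\big).
\end{equation}
In particular $\partial_X^kB\in\HS$.

The solution $q(t)=S_tq_0$ exists on a fixed interval $[-T_0,T_0]$, where its $H^{k+2}$ norm is bounded in terms of $k$. Moreover $\norm{q(t)}_*\le\norm{q_0}_{L^2}<\ep_0$ as long as it exists. By Proposition \ref{evol}, $S_t\phi$ exists on $[-T_0,T_0]$ and satisfies \eqref{ap2} there. It stays in $H^\infty$ by Proposition \ref{known}(a).

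If $\norm{\phi}_{L^2}\le\delta_2$, conservation of mass lets us repeat this step indefinitely, so the solution is global. By \eqref{scaling}, the same is true for every $\phi\in H^\infty$.

In particular $q$ is global. The first inequality in \eqref{compare} now holds for all $t$ and gives
\[
\norm{S_t\phi}_*\le\norm{q_0}_{L^2}+C\norm{B}\les\norm{\phi}_*.
\]
This is \eqref{ap1}. After decreasing $\delta_k$, we may therefore iterate the estimate on intervals of length $T_0$, which gives \eqref{ap2} for all $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\sigma=s+1/2$ and fix an integer $k\ge2$ with $k>\sigma$. If $\sigma>0$, then
\begin{equation}\label{besov}
\norm{f}_{H^s}^2\sim\norm{f}_*^2+\int_0^1\norm{\Delta_h^kf}_*^2\frac{dh}{h^{1+2\sigma}}.
\end{equation}
As $\lambda\to\infty$, we have $\norm{\phi}_{(\lambda)}\to0$ uniformly on compact subsets of $H^{-1/2}$. If $\sigma>0$, the convergence is uniform on bounded subsets of $H^s$. So \eqref{scaling} makes any such set as small as we wish in $\norm{\cdot}_*$. Part (a) now follows from Proposition \ref{apriori} and \eqref{besov}.

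For (b), let $\phi_n\in H^\infty$ converge in $H^s$. It suffices to show that $S_t\phi_n$ is Cauchy in $C([-T,T];H^s)$. Indeed, a map on a dense set that sends Cauchy sequences to Cauchy sequences has a unique continuous extension. Since $T$ is arbitrary, we may rescale so that $\sup_n\norm{\phi_n}_*$ is a small multiple of $\delta_k$.

Let $N\ge1$. Since $\norm{\phi_n}_{(N)}\le\norm{\phi_n}_*$, Proposition \ref{rough}(c) applies at scale $N$. It gives
\[
q_{n,N}=\Dr(\phi_n,B_{n,N}),\qquad P_{>N}q_{n,N}=0,\qquad\norm{B_{n,N}}\les\norm{P_{>N}\phi_n}_*.
\]
By Proposition \ref{rough}(a) at scale $1$, $\norm{q_{n,N}}_*\les\norm{\phi_n}_*$. Hence $\sup_t\norm{S_tq_{n,N}}_*<\ep_0$, by \eqref{ap1}. By Lemma \ref{inverse}, $\phi_n=\Dr(q_{n,N},\tilde B)$ with $\norm{\tilde B}\les\norm{P_{>N}\phi_n}_*$. By \eqref{regB} at scale $N$, $\partial_X^k\tilde B\in\HS$. Proposition \ref{evol} therefore gives
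\[
\sup_{|t|\le T}\norm{S_t\phi_n-S_tq_{n,N}}_*\les\norm{P_{>N}\phi_n}_*.
\]
The right side tends to zero as $N\to\infty$, uniformly in $n$.

For fixed $N$, Lemma \ref{cont} at scale $N$ shows that $q_{n,N}$ converges in $H^{-1/2}$ as $n\to\infty$. These functions are band-limited, so they converge in $H^\infty$. The limit has a global solution, and by Proposition \ref{known}(a) the solutions $S_tq_{n,N}$ converge in $C([-T,T];H^1)$. Thus $S_t\phi_n$ is Cauchy in $C([-T,T];H^{-1/2})$, which settles $s=-1/2$.

If $s>-1/2$, then \eqref{ap2} shows that
\[
\sup_n\sup_{|t|\le T}\int_0^{h_0}\norm{\Delta_h^kS_t\phi_n}_*^2\frac{dh}{h^{1+2\sigma}}\longrightarrow0\qquad(h_0\to0).
\]
By \eqref{besov}, the sequence is Cauchy in $C([-T,T];H^s)$.
\end{proof}

\section{Proof of Theorem \ref{ill}}

Let $\varphi$ and $\psi_N$ solve \eqref{laxy}, \eqref{laxt} with $u=0$. At $y=t=0$ we require $\hat\varphi\in C_c^\infty(-1,1)$, $\norm{\varphi}_{L^2(\R)}=1$ and $\psi_N=e^{iNx}\varphi$, where $N\ge4$. Put
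\[
p=\int_x^\infty|\varphi|^2,\qquad p_N=\int_x^\infty|\psi_N|^2,\qquad c_N=\int_x^\infty\bar\varphi\psi_N.
\]
Dress the zero solution by the kernel $\beta\big(\varphi(x)\overline{\psi_N(x')}+\psi_N(x)\overline{\varphi(x')}\big)$, with $\beta=1/20$. By \eqref{det} and the proof of Proposition \ref{evol},
\[
u_N=-2\partial_x^2\log\big(|1+\beta c_N|^2-\beta^2pp_N\big)
\]
is a solution in $C(\R;H^\infty)$, and $\norm{u_N(t)}_*\les1$.

Fix $t\ne0$. The product $\bar\varphi\psi_N$ has frequencies $N+O(1)$. So \eqref{free} gives $\norm{\bar\varphi\psi_N}_{L^2}\les N^{-1/2}$ and $\norm{c_N}_{L^2}\les N^{-3/2}$. Hence
\[
u_N+2\partial_x^2\ell_N\to0\ \text{ in }H^{-2},\qquad\ell_N=\log(1-\beta^2pp_N).
\]
Expanding the phase $\xi x-\xi^2y+4\xi^3t$ about $\xi=N$, we find
\[
p_N(x,y,t)=p(\tilde x,\tilde y,t),\qquad\tilde x=x-2Ny+12N^2t,\quad\tilde y=y-12Nt.
\]
The inverse change of variables is $x=\tilde x+2N\tilde y+12N^2t$, $y=\tilde y+12Nt$. We also have $\norm{x\varphi}_{L^2_x}\le C_t(1+|y|)$.

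Let $t>0$. By Chebyshev's inequality, $p_N\to0$ for fixed $(x,y)$, and $p\to0$ for fixed $(\tilde x,\tilde y)$. The function $w=|p_{xx}|+p_x^2$ belongs to $L^2(\R^2)$, by \eqref{free} and the bound $|\varphi|\le C_t(1+|y|)^{-1/2}$. Moreover
\[
|\partial_x^2\ell_N|\les p_N\,w(x,y)+p\,w(\tilde x,\tilde y)+|\varphi\psi_N|^2.
\]
The first two terms tend to zero in $L^2$ by dominated convergence, in the variables $(x,y)$ and $(\tilde x,\tilde y)$ respectively. The third is $O(N^{-1/2})$ in $L^2$. Thus $u_N(t)\to0$ in $H^{-2}$. Being bounded in $H^{-1/2}$, it tends to zero in $H^s$ for every $s<-1/2$.

Let $t<0$. Now $p_N\to1$ pointwise, so $u_N(t)\to-2\partial_x^2\log(1-\beta^2p)$ in the sense of distributions. This limit is not zero, because the logarithm is bounded and is not constant in $x$.

For $T<0$ we take $\phi_N=u_N(-T/2)$, so that $S_T\phi_N=u_N(T/2)$. The case $T>0$ follows from the symmetry $(x,t)\mapsto(-x,-t)$. \qed

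\begin{thebibliography}{99}

\bibitem{BS} J. L. Bona and R. Smith, The initial-value problem for the Korteweg--de Vries equation, Philos. Trans. Roy. Soc. London Ser. A 278 (1975).

\bibitem{Bo} J. Bourgain, On the Cauchy problem for the Kadomtsev--Petviashvili equation, Geom. Funct. Anal. 3 (1993).

\bibitem{Ca} R. Carles, Norm inflation and loss of regularity in negative Sobolev spaces for KdV and KP, arXiv:2605.23698.

\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).

\bibitem{DLP} S. Donmazov, J. Liu and P. Perry, Large-time asymptotics for the Kadomtsev--Petviashvili I equation, arXiv:2409.14480.

\bibitem{Dr} V. S. Dryuma, Analytic solution of the two-dimensional Korteweg--de Vries equation, JETP Lett. 19 (1974).

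\bibitem{Guo} Z. Guo, Remark on the low regularity well-posedness of the KP-I equation, arXiv:2408.14932.

\bibitem{GM} Z. Guo and L. Molinet, On the well-posedness of the KP-I equation, arXiv:2404.12364.

\bibitem{GPW} Z. Guo, L. Peng and B. Wang, On the local regularity of the KP-I equation in anisotropic Sobolev space, J. Math. Pures Appl. 94 (2010).

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{IT} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, Forum Math. Pi 11 (2023).

\bibitem{IKT} A. D. Ionescu, C. E. Kenig and D. Tataru, Global well-posedness of the KP-I initial-value problem in the energy space, Invent. Math. 173 (2008).

\bibitem{Ke} C. E. Kenig, On the local and global well-posedness theory for the KP-I equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).

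\bibitem{KV} R. Killip and M. Vi\c san, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019).

\bibitem{KSS} S. Kinoshita, A. Sanwal and R. Schippa, Improved well-posedness for quasilinear and sharp local well-posedness for semilinear KP-I equations, arXiv:2408.16348.

\bibitem{KT} H. Koch and N. Tzvetkov, On finite energy solutions of the KP-I equation, Math. Z. 258 (2008).

\bibitem{Ma} S. V. Manakov, The inverse scattering transform for the time-dependent Schr\"odinger equation and Kadomtsev--Petviashvili equation, Physica D 3 (1981).

\bibitem{MS} V. B. Matveev and M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.

\bibitem{MST1} L. Molinet, J.-C. Saut and N. Tzvetkov, Well-posedness and ill-posedness results for the Kadomtsev--Petviashvili-I equation, Duke Math. J. 115 (2002).

\bibitem{MST2} L. Molinet, J.-C. Saut and N. Tzvetkov, Global well-posedness for the KP-I equation, Math. Ann. 324 (2002); correction, 328 (2004).

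\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem. I, Funct. Anal. Appl. 8 (1974).

\bibitem{Zh} X. Zhou, Inverse scattering transform for the time dependent Schr\"odinger equation with applications to the KPI equation, Comm. Math. Phys. 128 (1990).

\end{thebibliography}

\end{document}
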